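\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\Gm{\mathbb G_m}\def\bA{\mathbf A}\def\bP{\mathbf P}\def\bH{\mathbf H}
\def\rD{\mathrm D}\def\Db{\mathrm D^b}\def\MF{\mathrm{MF}}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cO{\mathcal O}\def\cC{\mathcal C}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cN{\mathcal N}
\def\sHom{R\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\rk}{rk}

\title{Stability conditions on graded Landau--Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $Y$ be a smooth quasi-projective complex variety with a $\Gm$-action, and let $W$ be a homogeneous function of nonzero degree with proper critical locus. We show that the category of graded matrix factorizations of $W$ admits a Bridgeland stability condition. The case $(X\times\bA^1,x^2)$ is Li's theorem for a smooth projective variety $X$.
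\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Li \cite{Li} constructed stability conditions on $\Db(X)$ for every smooth complex projective variety $X$. We extend this theorem to \emph{graded Landau--Ginzburg models}. Such a model is a smooth quasi-projective variety $Y$ with a $\Gm$-action, together with a nonzero regular function $W$ such that $W(ty)=t^dW(y)$ for some $d\ne0$. Following Orlov \cite{Orl}, its category of graded matrix factorizations is
\begin{equation}\label{eq:MF}
\MF(Y,W)=\Db_{\Gm}(Y_0)/\mathrm{Perf}_{\Gm}(Y_0),\qquad Y_0=\{W=0\}.
\end{equation}

\begin{Thm}\label{thm:main}
Let $(Y,W)$ be a graded Landau--Ginzburg model with proper critical locus. Then $\MF(Y,W)$ admits a stability condition. Its central charge $Z$ is a linear combination of Euler pairings, and for each object $G$ there is a constant $C_G$ with
\[
\textstyle\sum_k\dim\Hom(G,E[k])\le C_G\,|Z(E)|\qquad\text{for all semistable }E.
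\]
\end{Thm}

The inequality bounds every Euler pairing by the central charge, which gives full numerical support as in \cite{Che}. Since $\MF(X\times\bA^1,x^2)\cong\Db(X)$, the theorem contains Li's, which is an input to the proof. Neither hypothesis can simply be dropped. If $d=0$, then $[2]\cong\mathrm{id}$. Without properness one can obtain $\Db(\bA^1)$, which has no stability condition \cite{Kaw}.

We deduce Theorem \ref{thm:main} from a statement that allows twisted potentials and arbitrary critical loci. A quasi-projective $\Gm$-variety is \emph{semiprojective} if its fixed locus is projective and $\lim_{t\to0}ty$ exists for every point $y$.

\begin{Thm}\label{thm:semi}
Let $Y$ be smooth and semiprojective, and let $L$ be an equivariant line bundle of positive weight on every fixed component.
\begin{enumerate}
\item $\Db_{\Gm}(Y)$ admits a stability condition $\sigma$ with $\sigma\otimes L=\sigma[2]$.
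\item For every nonzero invariant section $W$ of $L$, the category \eqref{eq:MF} admits a stability condition. Its semistable objects are the images of the complexes on $Y_0$ whose pushforward to $Y$ is $\sigma$-semistable.
\end{enumerate}
\end{Thm}

For example, let $Y$ be the total space of a vector bundle. The relative version of Orlov's theorem \cite{BDFIK} identifies \eqref{eq:MF} with a Kuznetsov component, and we obtain the following.

\begin{Cor}
Let $V$ be a vector bundle of rank $r$ on a smooth projective variety $X$, and let $\mathcal X\subset\bP(V)$ be a flat family of hypersurfaces of degree $d<r$. Then the component $\mathrm{Ku}(\mathcal X/X)$ in
\[
\Db(\mathcal X)=\langle \mathrm{Ku}(\mathcal X/X),\ \Db(X),\dots,\Db(X)\otimes\cO(r-d-1)\rangle
\]
admits a stability condition.
\end{Cor}

Li's theorem has been extended to projective schemes and families \cite{LLL}, to full numerical support \cite{Che}, and to twisted varieties \cite{ZLi}. The problem of treating semiorthogonal components is raised in \cite{LLL}. When $Y$ is an affine space with positive weights, Toda \cite{Tod} conjectured that $\MF(Y,W)$ has a stability condition of Gepner type. This was proved for quintic threefolds in \cite{OAI}, for Fano hypersurfaces of degrees $3$, $4$, $6$ by Wu \cite{Wu}, and for all smooth projective hypersurfaces by Aravena, Liu and Tevelev \cite{ALT}. In those cases the fixed locus is one point. Here it may have any number of components, of any dimension and with any normal bundles. We do not treat the case where $Y$ is a Deligne--Mumford stack.

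\subsection*{Bridgeland stability conditions}
We follow \cite{Bri} and \cite[Section 1]{Li}. A \emph{stability condition} $(\cP,Z)$ consists of a slicing and a compatible central charge. The central charge factors through a homomorphism $v$ to a lattice of finite rank, and $\|v(E)\|\le C|Z(E)|$ for semistable $E$. The \emph{phases} of an object are those of its Harder--Narasimhan (HN) factors $A$, and its \emph{mass} is $m=\sum|Z(A)|$. Two slicings are at distance at most $\epsilon$ if $\cQ(\phi)\subset\cP([\phi-\epsilon,\phi+\epsilon])$ for all $\phi$; this relation is symmetric.

\begin{Def}
An autoequivalence $\Theta$ is \emph{$\delta$-close to rotation by $\beta$} if every $E\in\cP(\phi)$ satisfies
\[
\Theta E\in\cP([\phi+\beta-\delta,\phi+\beta+\delta]),\qquad |Z(\Theta E)-e^{i\pi\beta}Z(E)|\le\delta|Z(E)|.
\]
\end{Def}

\noindent\textbf{Convention.} We work over $\mathbb C$, and all functors are derived. We write $\rD_T(Y)$ for the bounded $T$-equivariant derived category, and $\rD(Y)$ when $T=\Gm$. The twist by the character $t^w$ is denoted $(w)$ and has weight $w$. Thus tangent directions contracted as $t\to0$ have positive weight. A line bundle is identified with the functor of tensoring by it, and
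\[
\Psi=L^{-1}[2].
\]

\noindent\textbf{Proof strategy.} We use the following results and ideas.
\begin{itemize}
\item \cite{Li,LLL,Che} The large volume stability conditions on a projective variety, with their mass-Hom bound and full support.
\item \cite{BB,HL} The Bia\l ynicki-Birula decomposition and the associated weight filtrations.
\item \cite{Lan,AP} Langton's elementary modifications.
\item \cite{BBD,Ach,BPPW} Gluing of t-structures along a stratification, and the idea of giving massless objects a small mass.
\end{itemize}
There are four steps.
\begin{enumerate}
\item[Step 1.] Section \ref{sec:fixed}: each fixed component has a $\Psi$-invariant stability condition on which line bundles act almost as rotations.
\item[Step 2.] Theorem \ref{thm:cell}: it extends to the attracting cell.
\item[Step 3.] Theorem \ref{thm:glue}: the cells can be glued, each being much lighter than the preceding ones.
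\item[Step 4.] Proposition \ref{prop:langton}: the result descends to $\MF(Y,W)$.
\end{enumerate}
Step 2 rests on Proposition \ref{prop:line}, which concerns twisted tensor products with quivers of type $A$. It was suggested by the polygon picture of \cite{HKS}; tensor products of type $A$ quiver categories are also the starting point of \cite{ALT}. The main point of Step 3 is the estimate \eqref{eq:key}.

\section{Mass and deformation}
For a stability condition $(\cP,Z)$ and $t\in\mathbb R$, put
\[
\ell_t(E)=\sum |Z(A)|\sin\pi(\phi(A)-t),
\]
summed over the HN factors $A$ of $E$ with phase in $(t,t+1]$. For the mass, part (1) below is due to Ikeda \cite{Ike}.

\begin{Lem}\label{lem:mass}
\begin{enumerate}
\item The functions $\ell_t$ and $m$ are additive on direct sums and subadditive on triangles.
\item A triangle $B\to E\to A$ with $A\in\cP(>t)$, $B\in\cP(<t)$ and $m(E)=m(A)+m(B)$ splits.
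\item The mass takes finitely many values below any bound.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $H^*$ be cohomology for the heart $\cP((t,t+1])$. Then $\ell_t(E)=\operatorname{Im}(e^{-i\pi t}Z(H^0E))$, and $\ell_t$ is additive and nonnegative on this heart. The long exact sequence and the formula $m=\frac\pi2\int\ell_t\,dt$ give (1).

In (2), continuity of $\ell_s$ in $s$ gives $\ell_t(E)=\ell_t(A)$. So the image of $H^0A\to H^0(B[1])$ lies in $\cP(t+1)$. It vanishes because $B[1]\in\cP(<t+1)$. Since $\Hom(A,B[1])=\Hom(H^0A,H^0(B[1]))$, the triangle splits. Part (3) follows from the support property.
\end{proof}

\begin{Lem}[{\cite[Section 7 and Lemma 6.4]{Bri}}]\label{lem:def}
Let $\cP$ be a slicing, let $Z$ factor through a lattice map $v$, and let $0<\epsilon<1/20$. Suppose that every nonzero $E\in\cP(\phi)$ satisfies $\|v(E)\|\le C|Z(E)|$ and $Z(E)\in\mathbb R_{>0}e^{i\pi\psi}$ with $|\psi-\phi|<\epsilon$. Then there is a stability condition $(\cQ,Z)$ with $\cQ$ at distance at most $\epsilon$ from $\cP$. No other slicing compatible with $Z$ is at distance less than $1-\epsilon$ from $\cP$.
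\end{Lem}

In \cite[Theorem 7.1]{Bri} the slicing $\cP$ has a central charge of its own. The proof there uses only two facts: the inequality $|\psi-\phi|<\epsilon$, and the finite length of $\cP(I)$ for intervals of length at most $1/2$. The second holds here because $Z$ maps $\cP(I)$ into a strictly convex sector and $|Z|$ is bounded below on nonzero semistable objects. The support property for $\cQ$ follows by summing over the $\cP$-factors.

\section{Inducing stability conditions}
Consider exact functors $\cG\xleftarrow{F}\cR\xrightarrow{q}\cC$, where $F$ has a left adjoint $F^L$. Let $\Xi$ denote autoequivalences of $\cR$ and $\cG$ commuting with $F$. Assume:
\begin{enumerate}
\item[(L1)] The counit $F^LFE\to E$ has cone $\Xi E$, and the unit $A\to FF^LA$ has cone $\Xi A[-1]$.
\item[(L2)] The functor $q$ is essentially surjective and $qF^L=0$. If $\Hom(E,\Xi^jE')=0$ for all $j$, then $\Hom(qE,qE')=0$.
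\item[(L3)] Given $E,E'\in\cR$, we have $\Hom(\Xi^jE,E')=0$ for $j\gg0$. Given $A,B\in\cG$ and $j\gg0$, every $E$ with $FE\cong\Xi^jA\oplus B$ lies in a triangle $E'\to E\to E''$ with $FE'\cong\Xi^jA$ and $FE''\cong B$.
\end{enumerate}

\begin{Prop}\label{prop:langton}
Let $(\cP,Z)$ be a $\Xi$-invariant stability condition on $\cG$ such that $v\circ F$ factors through $\mathrm K_0(\cC)$. Then the categories $\{qE\mid FE\in\cP(\phi)\}$ define a stability condition on $\cC$, with central charge $qE\mapsto Z(FE)$. The phases of $qE$ lie in $[\phi^-(FE),\phi^+(FE)]$.
\end{Prop}
\begin{proof}
Suppose that $FE\in\cP(\phi)$ and $FE'\in\cP(<\phi)$. By (L1) and adjunction, each map $\Hom(\Xi^{j+1}E,E')\to\Hom(\Xi^jE,E')$ is onto. By (L3) all these groups vanish, so $\Hom(qE,qE')=0$. In particular, $FE=0$ implies $qE=0$.

We construct an HN filtration of $qE$, with phases in the stated interval, by induction on $m(FE)$. This is allowed by Lemma \ref{lem:mass}(3). If $FE$ is not semistable, choose a triangle $A\to FE\to B$ with nonzero $A\in\cP(>t)$ and $B\in\cP(<t)$. Put $E_1=\Cone(F^LA\to E)$. Then $qE_1\cong qE$, and (L1) with the octahedral axiom gives a triangle
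\[
B\to FE_1\to\Xi A.
\]
If $m(FE_1)<m(FE)$, we conclude by induction. Otherwise $FE_1\cong\Xi A\oplus B$ by Lemma \ref{lem:mass}, and we repeat the modification. If the mass never drops, we obtain $E_j$ with $qE_j\cong qE$ and $FE_j\cong\Xi^jA\oplus B$ for every $j$. For large $j$, the induction hypothesis applies to the two objects provided by (L3). Their phases lie on opposite sides of $t$, so their filtrations combine into one for $qE$. The support property is inherited from $\cG$.
\end{proof}

\section{Stability conditions on fixed components}\label{sec:fixed}
Let $X\subset\bP^n$ be a smooth projective variety. Let $\sigma_a$ be Li's stability condition on $X$ with parameters $(a,0)$, where $a$ is a large square. The symbol $o(1)$ denotes a quantity tending to $0$ as $a\to\infty$, uniformly in the objects concerned.

\begin{Thm}[\cite{Li,LLL,Che}]\label{thm:Li}
\begin{enumerate}
\item Each $\sigma_a$ has the support property for $\mathrm K_{\mathrm{num}}(X)$. For each $G$ one has $\dim\Hom(G,F)\le C_{a,G}\,m(F)$.
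\item There is $N$, independent of $a$, such that sheaves have phases in $[-N,N]$ and objects of $\cP((0,1])$ have cohomology sheaves in degrees $[-N,N]$.
\item The line bundles $\cO(\pm1)$ are $o(1)$-close to rotation by $0$.
\end{enumerate}
\end{Thm}
\begin{proof}
Part (1) is \cite[Theorem 1.3]{LLL} with \cite[Corollary B]{Che}. Part (2) is in the proof of \cite[Theorem 6.5]{Li}.

For (3), recall that $\sigma_a$ is induced from $\sigma^{a,0}$ on a power of an elliptic curve, where twisting by the pullback of $\cO(\pm1)$ gives $\sigma^{a,\pm2}$. These two are induced, through multiplication by $\sqrt a$, from $\sigma^{1,0}$ and $\sigma^{1,\pm2/a}$. The latter converges to $\sigma^{1,0}$; see \cite[Proposition 5.4]{Li} and its proof. The inducing functors preserve HN filtrations and central charges. So (3) follows from the support property of $\sigma^{1,0}$.
\end{proof}

\begin{Lem}\label{lem:bundle}
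Let $V$ be a vector bundle on $X$. If $F$ is $\sigma_a$-semistable of phase $\phi$, then $F\otimes V$ has phases $\phi+o(1)$, and $Z(F\otimes V)=(\rk V+o(1))Z(F)$.
\end{Lem}
\begin{proof}
By Theorem \ref{thm:Li}(2), tensoring with any vector bundle moves phases by at most a constant $c$ depending only on $N$. Take a resolution $0\to V'\to P_{l-1}\to\dots\to P_0\to V\to0$ with $l>c$ and each $P_i$ a sum of powers of $\cO(1)$. It gives $\phi^-(F\otimes V)\ge\phi-o(1)$. The upper bound follows by adjunction from the lower bound for $V^\vee$.

Choose semistable objects $F_a$ along a sequence $a\to\infty$, and put $u_a(V)=Z(F_a\otimes V)/Z(F_a)$. The argument of $u_a(V)$ tends to $0$. An exact sequence $0\to V'\to\cO(-j)^{\oplus r}\to V\to0$ then shows that $u_a(V)$ is bounded. A limit $u$ along an ultrafilter is additive and nonnegative on vector bundles, with $u(\cO)=1$ and $u(V\otimes\cO(1))=u(V)$. It suffices to show that $u=\rk$.

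Otherwise, replacing $V$ by $V'$ if necessary, we have $u(V)=\rk V-e$ with $e>0$. We may assume that $V$ is globally generated. The quotient of $V^{\oplus k}$ by a suitable trivial subbundle has rank at most $\dim X$. On this quotient $u\le\dim X-ke$, which is negative for large $k$, a contradiction.
\end{proof}

Now let $\Gm$ act trivially on $X$, and let $L$ have weight $d>0$. Every object of $\rD(X)$ is uniquely a finite sum of objects $\Psi^jF(w)$ with $j\in\mathbb Z$, $0\le w<d$ and $F\in\Db(X)$. Define the stability condition $\tau=\tau_a$ as the direct sum of copies of $\sigma_a$ in which $\Psi^jF(w)$ has phase $\phi(F)+2w/d$ and central charge $e^{2\pi iw/d}Z(F)$. It is $\Psi$-invariant, with lattice $\mathrm K_{\mathrm{num}}(X)^d$. Lemma \ref{lem:bundle} and Theorem \ref{thm:Li}(2) give:
\begin{enumerate}
\item[(T1)] A line bundle of weight $w$ is $o(1)$-close to rotation by $2w/d$.
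\item[(T2)] Tensoring with a sheaf of weight $w$ moves phases by $2w/d+O(1)$, with a constant independent of $a$, $w$ and the sheaf.
\end{enumerate}
For $G,F\in\rD(X)$ put $\bH^k_G(F)=\bigoplus_jH^k(X,G\otimes\Psi^jF)^{\Gm}$ and $\chi_G=\sum_k(-1)^k\dim\bH_G^k$.

\begin{Lem}\label{lem:gen}
Fix $a$. There are $G=G_1\oplus\dots\oplus G_p$ and $c$ such that $\tau$ has the support property for $v=(\chi_{G_i})_i$, and
\[
\ell_t(F)\le c\sum_{|k+t|\le c}\dim\bH^k_G(F)\qquad\text{for all $F$ and $t$.}
\]
Tensoring with a fixed object of $\rD(X)$ increases masses by at most a constant factor.
\end{Lem}
\begin{proof}
Take classical generators of $\Db(X)$ whose classes span $\mathrm K_{\mathrm{num}}(X)_{\mathbb Q}$, and let the $G_i$ be their twists by $(-w)$ for $0\le w<d$. This gives the first assertion. If $G_0$ is one of these generators, then $G_0\boxtimes G_0$ generates $\Db(X\times X)$ \cite{BV}. Applying this to the diagonal, every $F\in\Db(X)$ is a summand of an iterated extension of a fixed list of shifts of $R\Gamma(G_0\otimes F)\otimes G_0$. Lemma \ref{lem:mass}(1) gives the inequality. Integrating in $t$ and using Theorem \ref{thm:Li}(1),(2) gives the last assertion.
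\end{proof}

\section{Stability conditions on attracting cells}
Let $T=\Gm\times T'$, where $T'$ is an auxiliary torus acting trivially on $X$ and $L$. Weights refer to the first factor. We extend $\tau$ to $\rD_T(X)$ as a direct sum of copies indexed by the characters of $T'$.

A \emph{cell} is a smooth $T$-variety $S$ with an invariant affine morphism $\pi\colon S\to X$ such that $\pi_*\cO_S$ has nonpositive weights and weight zero part $\cO_X$. Then $X\subset S$ is the fixed locus. We use the \emph{weight filtration} \cite[Section 3]{HL}. Every $E\in\rD_T(S)$ has a finite filtration whose factors are the pullbacks of the weight summands of $E|_X$, in decreasing order of weight. It is compatible with pullback, and $\Hom(E,E')=0$ if all weights of $E|_X$ exceed those of $E'|_X$. In particular, equivariant line bundles on $S$ come from $X$.

\begin{Def}
Stability conditions $\sigma=(\cP,Z)$ on $\rD_T(S)$, given for all large $a$, are \emph{adapted} if:
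\begin{enumerate}
\item[(A1)] $Z(E)=Z_\tau(E|_X)$ and $\pi^*\cP_\tau(\phi)\subset\cP(\phi)$.
\item[(A2)] There is $C$, independent of $a$, such that $E|_X\in\cP_\tau([\phi-C,\phi+C])$ and $m(E|_X)\le C|Z(E)|$ for all $E\in\cP(\phi)$.
\item[(A3)] Property (T1) holds for $\sigma$. Moreover, $\Psi$ and the characters of $T'$ preserve $\sigma$.
\end{enumerate}
\end{Def}
By (A2), $\sigma$ has the support property for $E\mapsto v(E|_X)$.

\begin{Lem}\label{lem:pos}
Let $\sigma$ be adapted, and let $V$ be an equivariant vector bundle on $S$ with positive weights along $X$. For $a\gg0$, tensoring with $V$ does not decrease $\phi^-$, and tensoring with $V^\vee$ does not increase $\phi^+$. The same then holds for all symmetric and exterior powers.
\end{Lem}
\begin{proof}
By the weight filtration, we may assume that $V$ comes from $X$ and has a single weight $w>0$. By (A1), (A2) and the weight filtration, (T2) holds for $\sigma$ and bundles coming from $X$. The resolution argument of Lemma \ref{lem:bundle} shows that $V$ raises $\phi^-$ by at least $2w/d-o(1)$. The claim for $V^\vee$ follows by adjunction. Symmetric and exterior powers are summands of tensor powers.
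\end{proof}

\begin{Prop}\label{prop:line}
Let $S$ be a cell with an adapted stability condition $\sigma$, and let $\widetilde S$ be the total space of an equivariant line bundle $M$ of weight $w>0$. Let $\widetilde T=T\times\Gm$ act on $\widetilde S$, the new factor scaling the fibers. Then $\rD_{\widetilde T}(\widetilde S)$ has an adapted stability condition.
\end{Prop}
\begin{proof}
Let $p$ be the projection and $i$ the zero section. Decompose $\rD_{\widetilde T}(S)=\bigoplus_k\cD_k$ by the characters of the new factor, with $M\in\cD_1$. Write $E_k$ for the $\cD_k$-component of $i^*E$. We have $i^!E=i^*E\otimes M[-1]$, and triangles
\begin{equation}\label{eq:koszul}
p^*(F\otimes M^{-1})\to p^*F\to i_*F.
\end{equation}
Every $E$ is filtered by the objects $p^*E_k$. For $F\in\cD_k$ and $F'\in\cD_l$, the group $\Hom(p^*F,p^*F')$ equals $\Hom(F,F'\otimes M^{k-l})$ if $k\le l$, and vanishes otherwise. Both $p^*$ and $i_*$ are fully faithful on each $\cD_k$.

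Put $\alpha=2w/d$. For $\theta\ge\alpha$, let $(\cP_\theta,Z_\theta)$ be the direct sum of copies of $\sigma$, rotated so that phases on $\cD_k$ increase by $k(\theta-\alpha)$. Then $M^{\pm1}$ is $\delta$-close to rotation by $\pm\theta$, where $\delta=o(1)$ is independent of $\theta$. Fix numbers
\[
\max\{0,(1-\alpha)/2\}<c<c'<1/2.
\]
Let $\cG_n$ consist of the objects with $E_k=0$ for $|k|>n$. We seek a stability condition $(\cQ_\theta,Z_\theta\circ i^*)$ on $\cG_n$ satisfying
\[
i^*\cQ_\theta(\phi)\subset\cP_\theta([\phi-c,\phi+c])\quad\text{for all }\phi.\tag{$\mathrm H_c$}
\]
This condition implies that semistable objects satisfy
\begin{equation}\label{eq:cone}
m(i^*E)\le|Z_\theta(i^*E)|/\cos\pi c.
\end{equation}

\noindent\textbf{Claim.} Suppose that $\cQ_\theta$ satisfies $(\mathrm H_{c'})$. Then $p^*$ preserves semistability and phases on $\cD_k$ for $|k|\le n$. If also $\theta\le1+\delta$, then $(\mathrm H_c)$ holds, once $\delta$ is small in terms of $\alpha,c,c'$.

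\begin{proof}[Proof of the Claim]
Let $G\to E\to G'$ be the truncation of $E$ at a phase $t$. If $E_k=0$, then $G'_k\cong G_k[1]$ lies in $\cP_\theta(\le t+c')\cap\cP_\theta(>t+1-c')=0$. So the condition $E_k=0$ passes to HN factors. In particular, $\cQ_\theta$ restricts to $p^*\cD_k$. The restriction is compatible with $Z_\theta$ and is at distance at most $c'$ from $\cP_\theta$. By Lemma \ref{lem:def} it equals $\cP_\theta$.

Put $b=(1-\theta)/2$. We show that
\begin{equation}\label{eq:side}
i_*F\text{ has phases }\phi+b+O(\delta)\quad\text{for }F\in\cP_\theta(\phi)\cap\cD_k,\ -n<k\le n,
\end{equation}
with a constant depending only on $\alpha$. If $|\theta-1|\le\delta$, this follows from \eqref{eq:koszul}. So assume $\theta+\delta\le1$.

An object $G$ with $G_l=0$ for $l\ne k-1,k$ is the cone of a map $p^*(A\otimes M^{-1})\to p^*B$, given by some $u\colon A\to B$ in $\cD_k$. It lies in a triangle $i_*A\to G\to p^*C(G)$ with $C(G)=\Cone(u)$. Here $C$ is an exact functor, since $C(G)\otimes M^{-1}$ is the $\cD_{k-1}$-component of $p_*G$. For $F'\in\cD_k$ we have
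\[
\Hom(G,p^*F')=\Hom(C(G),F'),\qquad \Hom(p^*(F'\otimes M^{-1}),G)=\Hom(F',C(G)).
\]
Apply this to the truncation $G\to i_*F\to G'$ at $t$, for any $F\in\cD_k$. We get $C(G)\in\cP_\theta(>t)$ and $C(G')\in\cP_\theta(\le t+\theta+\delta)$. As $C(i_*F)=0$, we also have $C(G')\cong C(G)[1]$. So both vanish, and $\cQ_\theta$ restricts to $i_*\cD_k$.

This restriction is at distance at most $c'$ from $\cP_\theta$. On a $\cP_\theta$-semistable $F$, its central charge is
\[
Z_\theta(F)-Z_\theta(F\otimes M^{-1})=\bigl(2\sin(\pi\theta/2)e^{i\pi b}+O(\delta)\bigr)Z_\theta(F).
\]
Since $c'+b<c'+\frac12<1$, Lemma \ref{lem:def}, applied to $\cP_\theta$ with phases increased by $b$, gives \eqref{eq:side}.

Now let $E\in\cQ_\theta(\phi)$. By \eqref{eq:side} and the adjunction $i^*\dashv i_*$, we have $\phi^-(E_k)\ge\phi-b-O(\delta)$ for $k>-n$. The adjunction $i_*\dashv i^!$ gives
\[
\phi^+(E_k)\le\phi-b+1-\theta+O(\delta)=\phi+b+O(\delta)\qquad\text{for }k<n.
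\]
At the two ends, $\Hom(E,p^*F)=\Hom(E_{-n},F)$ for $F\in\cD_{-n}$, and $\Hom(p^*F,E)=\Hom(F,E_n)$ for $F\in\cD_n$. Hence $\phi^-(E_{-n})\ge\phi\ge\phi^+(E_n)$. This proves $(\mathrm H_c)$.
\end{proof}

We start at $\theta=\max\{\alpha,1+\delta\}$, where one can glue as in \cite{CP}. Let $F\in\cD_k$ and $F'\in\cD_l$ be semistable with $\phi(F)>\phi(F')$. Then $\Hom(p^*F,p^*F')=0$, and for $k\ne l$ also $\Hom(p^*F,p^*F'[1])=0$. Refine the filtration of $E$ by the HN filtrations of the $E_k$, and exchange adjacent factors that are out of order. This shows that the extension closures of the $p^*\cP_\theta(\phi)$ form a slicing. It satisfies $(\mathrm H_c)$.

Next we decrease $\theta$. By \eqref{eq:cone} and Lemma \ref{lem:def}, we can deform by a step of size depending only on $n,c,c'$, so that $(\mathrm H_{c'})$ holds afterwards. The Claim restores $(\mathrm H_c)$. After finitely many steps we reach $\theta=\alpha$.

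By the Claim and the filtration by the $p^*E_k$, two solutions of $(\mathrm H_c)$ are at distance at most $c$, hence equal. The solution on $\cG_{n+1}$ restricts to $\cG_n$, by the first paragraph of the proof of the Claim. So the solutions define a slicing $\cQ$ on the union $\rD_{\widetilde T}(\widetilde S)$. It satisfies (A1) and (A2).

Finally, let $\Theta$ be a shifted line bundle that is $\delta'$-close to rotation by $\beta$ for $\cP_\alpha$, and let $E\in\cQ(\phi)$. The same filtration shows that $\Theta E$ has phases within $c+\delta'$ of $\phi+\beta$. By \eqref{eq:cone}, $Z(\Theta E)=(e^{i\pi\beta}+O(\delta'))Z(E)$. Lemma \ref{lem:def} then improves the bound on phases to $O(\delta')$. This includes the case $\delta'=0$, and proves (A3).
\end{proof}

\begin{Lem}\label{lem:cone}
Let $S'\subset S$ be a closed embedding of cells, and let $N$ be the total space of its normal bundle, with $T\times\Gm$ acting. If $\rD_{T\times\Gm}(N)$ has an adapted stability condition, so does $\rD_T(S)$.
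\end{Lem}
\begin{proof}
Let $I$ be the ideal of $S'$, and let $\widehat S=\operatorname{Spec}_S\bigoplus_{j\in\mathbb Z}I^j\hbar^{-j}$ be the deformation to the normal cone. We apply Proposition \ref{prop:langton} to $\cR=\rD_{T\times\Gm}(\widehat S)$. Let $F$ and $q$ be the restrictions to $N=\{\hbar=0\}$ and to $S=\{\hbar=1\}$. Let $\Xi=\cO(N)$, a character of the new factor.

Condition (L1) follows from the Koszul resolution of $\cO_N$. Condition (L2) holds because $q$ is the localization inverting $\hbar$. Grade functions on $\widehat S$ by twice their original weight, and give $\hbar$ weight $-1$. This one-parameter subgroup contracts $\widehat S$ to $X$, and $\Xi$ has positive weight for it. Its weight filtration gives (L3).

The weight filtration on $X\times\bA^1\subset\widehat S$ shows that $(qE)|_X$ is an iterated extension of the graded pieces of $(FE)|_X$. Hence $v\circ F$ descends, and (A2) is inherited. Pullbacks from $X$ and line bundles are compatible with $F$ and $q$. So (A1) and (A3) follow from Proposition \ref{prop:langton}.
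\end{proof}

The next lemma is a variant of Polishchuk's inducing construction \cite{Pol}.

\begin{Lem}\label{lem:surj}
Let $\rho\colon\widetilde V\to V$ be a surjection of equivariant vector bundles on $X$ with positive weights, regarded as cells. If $(\cP,Z)$ is adapted on $\widetilde V$, then the categories $\{E\mid\rho^*E\in\cP(\phi)\}$ define an adapted stability condition on $V$.
\end{Lem}
\begin{proof}
Put $K=\ker\rho$ and fix $t$. Let $\cN$ consist of the bounded equivariant complexes $B$ of quasi-coherent sheaves on $\widetilde V$ such that $\Hom(\cP(>t),B)=0$ and the weights of $\pi_*B$ are bounded above.

Let $JB$ be the fiber of $\rho^*\rho_*B\to B$. The functor $J$ is given by the ideal of the diagonal in $\widetilde V\times_V\widetilde V$, so it is exact for the standard t-structure. The powers of this ideal filter $JB$, with factors $B\otimes\operatorname{Sym}^jK^\vee$ for $j\ge1$. For weight reasons, a given coherent complex has no maps to a sufficiently deep step of the filtration. By Lemma \ref{lem:pos}, $J$ preserves $\cN$.

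Let $A\to\rho^*E\to B$ be the truncation at $t$, and put $E_0=E$, $B_0=B$. Given a triangle $A\to\rho^*E_j\to B_j$ with $B_j\in\cN$, let $E_{j+1}$ be the fiber of $E_j\to\rho_*B_j$. There is a triangle $\rho^*E_{j+1}\to A\to JB_j$, whose second map vanishes. So $A\to\rho^*E_j$ lifts to $\rho^*E_{j+1}$, with cone $B_{j+1}=JB_j[-1]$.

For large $j$, the complex $B_j$ lies in higher cohomological degrees than $A$. As $\rho$ is faithfully flat, a standard truncation of $E_j$ is coherent and pulls back to $A$. Thus the triangle $A\to\rho^*E\to B$ descends to $V$.

Suppose that $A=0$ and $\rho^*E'\in\cP(>t)$. Any map $E'\to E$ lifts to every $E_j$, since $\Hom(\rho^*E',B_j)=0$. It therefore vanishes for degree reasons. We have obtained a slicing, and (A1)--(A3) are inherited through $\rho^*$.
\end{proof}

\begin{Thm}\label{thm:cell}
Every cell $S$ has an adapted stability condition.
\end{Thm}
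\begin{proof}
Apply Lemma \ref{lem:cone} to $X\subset S$. After enlarging $T$, we may assume that $S$ is a vector bundle over $X$. By Lemma \ref{lem:surj}, we may assume that it is a sum of line bundles. Starting from $\tau$, add these one at a time by Proposition \ref{prop:line}. Each time, remove the new torus factor by applying Lemma \ref{lem:cone} to the zero section.
\end{proof}

\section{Stability conditions on Landau--Ginzburg models}
\subsection{From cells to $Y$}
Let $Y$ and $L$ be as in Theorem \ref{thm:semi}. Each fixed component $X$ carries the stability condition $\tau$ for a fixed large $a$. From now on constants may depend on these choices.

A \emph{test} consists of a smooth semiprojective variety $Y'$, an equivariant map $g\colon Y'\to Y$, and an object $G\in\rD(Y')$. It defines a cohomological functor
\[
\bH^k(E)=\bigoplus_{j\in\mathbb Z}H^k(Y',G\otimes g^*\Psi^jE)^{\Gm}.
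\]

\begin{Lem}\label{lem:loc}
There is a locally bounded function $\kappa\ge0$, vanishing near $-\infty$, such that
\[
\dim\bH^0(E)\le\sum_X\sum_A\kappa(\phi(A))\,|Z_\tau(A)|,
\]
where $X$ runs over the fixed components of $Y$ and $A$ over the HN factors of $E|_X$. If $Y'$ is projective, the same holds with another $\kappa$ vanishing near $+\infty$.
\end{Lem}
\begin{proof}
Filter $R\Gamma(Y',-)$ by local cohomology along the attracting cells, and then by order of poles. Push forward to the fixed components $Y'_i$, using the weight filtration. Functions on a cell have nonpositive weights, and its normal bundle has negative weights. Hence
\[
\dim H^0(Y',\mathcal F)^{\Gm}\le\sum_i\sum_{l\ge0}\dim H^0(Y'_i,\mathcal F|_{Y'_i}\otimes B_{i,l}[-c_i])^{\Gm},
\]
where $B_{i,l}$ is a vector bundle of weight $-l$ and $c_i$ is the codimension of the cell.

Take $\mathcal F=G\otimes g^*\Psi^jE$ and sum over $j$. The $i$-th term is a subadditive, $\Psi$-invariant function of $E|_X$, where $X\supset g(Y_i')$. So it suffices to bound it on semistable objects $F(w)$ of phase $\phi$, with $0\le w<d$ and $d$ the weight of $L|_X$. For weight reasons, the pair $(j,l)$ contributes only if $jd+l=O(1)$. For degree reasons, it contributes only if $\phi+2j=O(1)$. As $l\ge0$, nothing contributes when $\phi\ll0$. For bounded $\phi$, finitely many pairs contribute, and each contribution is $O(|Z(F)|)$ by Theorem \ref{thm:Li}(1).

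If $Y'$ is projective, we may use the repelling cells instead. This changes the sign of $l$.
\end{proof}

For a projective test, the two bounds show that $\bH^*(E)$ has finite total dimension. We call its Euler characteristic a \emph{test functional}. It is $\Psi$-invariant.

\begin{Thm}\label{thm:glue}
There is a $\Psi$-invariant stability condition on $\rD(Y)$ with the following properties. Its lattice map consists of test functionals. If $E$ is semistable of phase $\phi$, then its restriction to each fixed component has phases $\phi+O(1)$ and mass $O(|Z(E)|)$.
\end{Thm}
\begin{proof}
We use induction on the number of fixed components. Choose an ample equivariant line bundle, and a fixed component $X$ on which its weight is minimal. The attracting cell $i\colon S\hookrightarrow Y$ of $X$ is closed, and $U=Y\setminus S$ is semiprojective. If $U$ is empty, Theorem \ref{thm:cell} and Lemma \ref{lem:gen} apply. Otherwise, let $(\cP_U,Z_U)$ and $v_U$ be given by induction.

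Let $I$ be the ideal of $S$ and $N$ its normal bundle, which has negative weights. Take an adapted $(\cP_S,Z_S)$, with $a$ so large that Lemma \ref{lem:pos} applies to $N^\vee$.

The repelling cell $R$ of $X$ has projective closure in $Y$; see \cite[Section 1]{HR}. The weight of the ample bundle strictly decreases along complete nonconstant orbits, so this closure meets $S$ only in $X$. The intersection of $R$ and $S$ is transverse. By equivariant resolution, choose a smooth projective $\overline R\supset R$ with maps $g\colon\overline R\to Y$ and $\rho\colon\overline R\to X$ extending the inclusion and the projection. Then
\begin{equation}\label{eq:trans}
\rho_*g^*i_*F\cong F|_X.
\end{equation}
Take $G=\bigoplus G_i$ from Lemma \ref{lem:gen}, and let $\bH$ be defined by the test $(\overline R,g,\rho^*G)$. Let $v_X$ be the tuple of test functionals of the $\rho^*G_i$. Let $Z_X$ be the linear combination of them that expresses $Z_\tau$ in terms of the $\chi_{G_i}$. By \eqref{eq:trans}, $Z_X(i_*F)=Z_S(F)$.

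\smallskip\noindent\emph{Objects supported on $S$.}
Let $\cS\subset\rD(Y)$ be the category of these objects, and let $\cP_\cS(\phi)$ be the extension closure of $i_*\cP_S(\phi)$. The fiber of $i^*i_*F\to F$ is filtered by the objects $F\otimes\Lambda^jN^\vee[j]$ with $j\ge1$. Suppose that $F,F'$ are semistable with $\phi(F)>\phi(F')$. By Lemma \ref{lem:pos}, $\Hom(i_*F,i_*F')=0$, and every map $i_*F\to i_*F'[1]$ comes from $S$.

Given an object of $\cS$, filter it by pushforwards of semistable objects, with least total mass. Two adjacent factors that are out of order form the pushforward of an extension on $S$. This extension splits by minimality and Lemma \ref{lem:mass}, so the factors can be exchanged. Hence $(\cP_\cS,Z_X)$ is a stability condition on $\cS$, with lattice map $v_X$.

The filtration of $i^*i_*F$, together with (A2), (T2) and Lemma \ref{lem:gen}, shows that
\begin{equation}\label{eq:S1}
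A|_X\text{ has phases }\psi+O(1)\text{ and mass }O(m(A))\quad\text{for }A\in\cP_\cS(\psi).
\end{equation}
The same filtration shows that the categories $i_*\pi^*\Db(X)(w)$ form a semiorthogonal decomposition of $\cS$. By \eqref{eq:trans}, the components of $A$ are obtained by applying $i_*\pi^*$ to the weight summands of $\rho_*g^*A$. Thus $\ell_t(A)\le\ell_t(\rho_*g^*A)$ by (A1). Since $L|_R$ comes from $X$, Lemma \ref{lem:gen} gives
\begin{equation}\label{eq:S2}
\ell_t(A)\le c\sum_{|k+t|\le c}\dim\bH^k(A)\qquad\text{for all }A\in\cS.
\end{equation}

\smallskip\noindent\emph{The glued slicing.}
Define
\begin{align*}
\cP_0(>t)&=\{E\mid E|_U\in\cP_U(>t),\ i^*E\in\cP_S(>t)\},\\
\cP_0(\le t)&=\{E\mid E|_U\in\cP_U(\le t),\ i^!E\in\cP_S(\le t)\}.
\end{align*}
Define $\cP_0(\ge t)$ and $\cP_0(<t)$ likewise, and put $\cP_0(\phi)=\cP_0(\ge\phi)\cap\cP_0(\le\phi)$. This category contains $\cP_\cS(\phi)$. A map from $\cP_0(>t)$ to $\cP_0(\le t)$ vanishes on $U$, so it factors through an object of $\cS$. Truncating that object at $t$ shows that the map is zero.

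The cohomology sheaves of $I^n|_X$ have weights at least $n$ and lie in degrees $[-\rk N,0]$. By (T2), (A1) and (A2),
\begin{equation}\label{eq:In}
\begin{gathered}
-\otimes I^n\text{ raises $\phi^-$ of $i^*E$ and $E|_X$ by at least }2n/d-O(1),\\
\sHom(I^n,-)\text{ lowers $\phi^+$ of $i^!E$ and $E|_X$ by at least }2n/d-O(1).
\end{gathered}
\end{equation}
Given $E$, choose a triangle $A\to E\to B$ restricting to the truncation of $E|_U$ at $t$. Replacing $A$ by $A\otimes I^n$, we may assume that $A\in\cP_0(>t)$. For a new large $n$, let $A'$ be the part of $\sHom(\cO/I^n,B)\in\cS$ with phases greater than $t$. By \eqref{eq:In}, $B'=\Cone(A'\to B)$ lies in $\cP_0(\le t)$. The fiber of $E\to B'$ is an extension of $A'$ by $A$, so it lies in $\cP_0(>t)$.

The same arguments apply to the pair $\cP_0(\ge t),\cP_0(<t)$. Truncate $E$ in both ways at each phase of $E|_U$. Each resulting factor lies in some $\cP_0(\phi)$ or in $\cS$, where HN filtrations exist. So $\cP_0$ is a slicing, and it is $\Psi$-invariant.

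\smallskip\noindent\emph{The estimate.}
Let $E\in\cP_0(\phi)$ and $\mu=|Z_U(E|_U)|$. We show that there is $r\ge0$ with
\begin{equation}\label{eq:key}
e^{-i\pi\phi}Z_X(E)=r+O(\mu),\qquad\|v_X(E)\|+m(E|_X)=O(r+\mu),
\end{equation}
where the constants are independent of $E$ and $\phi$.

We may assume that $\phi\in(0,1]$. Since $i^!E=i^*E\otimes\det N[-\rk N]$, the phases of $i^*E$, and hence of $E|_X$, are bounded. The restrictions to the other fixed components have bounded phases and mass $O(\mu)$. Choose integers $0\ll k_0\ll n$ independent of $E$, and put
\[
E^-=\sHom(\cO/I^n,E),\qquad E^+=E\otimes\cO/I^n,\qquad B=\Cone(E^-\to E^+).
\]
By Lemma \ref{lem:pos}, $E^-\in\cP_\cS(\le\phi)$ and $E^+\in\cP_\cS(\ge\phi)$.

Apply the first bound of Lemma \ref{lem:loc} to $\sHom(I^n,E)$, and the second to $E\otimes I^n$. By \eqref{eq:In}, the component $X$ contributes nothing in degrees $|k|\le3k_0$. So in these degrees
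\begin{equation}\label{eq:tails}
\dim\bH^k(\sHom(I^n,E))+\dim\bH^k(E\otimes I^n)=O(\mu).
\end{equation}
There is a triangle $\sHom(I^n,E)\to B\to E\otimes I^n[1]$. By \eqref{eq:S2} and \eqref{eq:tails}, the HN factors of $B$ with phases in $[-2k_0,2k_0]$ have total mass $O(\mu)$.

Take cohomology for the heart $\cP_\cS((\phi-\frac12,\phi+\frac12])$, and put $M=H^0(E^+)$. We have $H^j(E^+)=H^j(B)$ for $j\le-2$, and an exact sequence
\[
0\to H^{-1}(E^+)\to H^{-1}(B)\to H^0(E^-)\xrightarrow{\,f\,}M\to H^0(B).
\]
The cokernel of $f$ is a subobject of $H^0(B)$ with phases in $[\phi,\phi+\frac12]$. By Lemma \ref{lem:mass}(1),
\[
m(\operatorname{coker}f)\le(\ell_{\phi-1/2}+\ell_\phi)(\operatorname{coker}f)\le(\ell_{\phi-1/2}+\ell_\phi)(H^0B)=O(\mu).
\]
Dually, using $\ell_{\phi-1/2}+\ell_{\phi-1}$, we get $m(\ker f)=O(\mu)$. It follows that the HN factors of $E^+$ with phases in $(\phi+\frac12,k_0]$ have total mass $O(\mu)$. It also follows that $Z_X(M)=Z_X(H^0E^-)+O(\mu)$. After multiplication by $e^{-i\pi\phi}$, the charges of the HN factors of $M$ lie in the first quadrant, and those of $H^0E^-$ lie in the fourth. Therefore, with $r=\operatorname{Re}(e^{-i\pi\phi}Z_X(M))$,
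\[
e^{-i\pi\phi}Z_X(M)=r+O(\mu),\qquad m(M)=r+O(\mu).
\]

It remains to compare $E$ with $M$. Let $E'$ be the truncation of $E^+$ to phases at most $k_0$. The fiber of $E\to E'$ is an extension of an object of $\cP_\cS(>k_0)$ by $E\otimes I^n$. The fiber of $E'\to M$ has mass $O(\mu)$.

By Lemma \ref{lem:loc} and \eqref{eq:S1}, $\bH^*(E)$ and $\bH^*(M)$ lie in a range of degrees independent of $k_0$. In this range, enlarged by one, $\bH$ vanishes on $\cP_\cS(>k_0)$. By \eqref{eq:tails}, \eqref{eq:S1} and Lemma \ref{lem:loc}, the map $\bH^*(E)\to\bH^*(M)$ therefore has kernel and cokernel of dimension $O(\mu)$. So $v_X(E)=v_X(M)+O(\mu)$.

By \eqref{eq:S1} and \eqref{eq:In}, all phases of the fiber of $E|_X\to E'|_X$ exceed those of $E|_X$. So $E|_X$ is a summand of $E'|_X$, which has mass $O(r+\mu)$. This proves \eqref{eq:key}.

\smallskip\noindent\emph{Conclusion.}
Put $v(E)=(v_U(E|_U),v_X(E))$ and $Z(E)=Z_U(E|_U)+\eta Z_X(E)$, with $\eta>0$. For $E\in\cP_0(\phi)$ we have
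\[
e^{-i\pi\phi}Z(E)=\mu+\eta r+O(\eta\mu).
\]
If $\mu=r=0$, then $E|_U=0$ and $E|_X=0$, so $E=0$. For small $\eta$, Lemma \ref{lem:def} thus gives a stability condition with central charge $Z$ whose slicing is close to $\cP_0$. It is $\Psi$-invariant by uniqueness. The bounds on restrictions hold on each $\cP_0(\phi)$, by \eqref{eq:key} and induction. They follow for the new semistable objects by summing over their $\cP_0$-factors.
\end{proof}

\subsection{From $Y$ to matrix factorizations}
\begin{proof}[Proof of Theorem \ref{thm:semi}]
Part (1) is Theorem \ref{thm:glue}. For (2), let $\iota\colon Y_0\hookrightarrow Y$ be the inclusion. We apply Proposition \ref{prop:langton} with
\[
\cR=\rD(Y_0),\qquad F=\iota_*,\qquad F^L=\iota^*,\qquad\Xi=\Psi,\qquad\cC=\MF(Y,W).
\]
Condition (L1) consists of the two standard triangles for a Cartier divisor. Since $\Psi$ lowers cohomological degrees by $2$, the standard t-structure gives (L3).

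The objects $\iota^*A$ are perfect, so the maps $E\to\Psi E$ become invertible in $\MF(Y,W)$. For perfect $P$ we have $\Hom(P,\Psi^jE)=0$ when $j\gg0$, because $Y_0$ has finite cohomological dimension. Hence
\begin{equation}\label{eq:colim}
\Hom_{\MF}(G,E)=\varinjlim_j\Hom_{\rD(Y_0)}(G,\Psi^jE),
\end{equation}
which gives (L2).

It remains to check that test functionals vanish on $\iota_*P$ for perfect $P$. Let $(Y',g,G)$ be a projective test. On the dense repelling cell of $Y'$, all sections of $g^*L$ have positive weight. So $g^*W=0$, and $g=\iota\circ g_0$ for a map $g_0$ to $Y_0$. By (L1), $g^*\iota_*P$ has class $[g_0^*P]-[\Psi g_0^*P]$. The sum over $j$ is finite for each of these two terms, by Lemma \ref{lem:loc} applied to $Y'$ itself, and the two sums cancel.
\end{proof}

\subsection{From semiprojective varieties to proper critical loci}
\begin{proof}[Proof of Theorem \ref{thm:main}]
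Inverting the action if necessary, we may assume that $d>0$. Embed $Y$ equivariantly in some $\bP^n$, and equivariantly resolve the closure of the graph of $W$ in $\bP^n\times\bA^1$. We obtain a smooth variety $\overline Y$, containing $Y$ as an open subset, on which $W$ extends to a projective morphism to $\bA^1$. Then $\overline Y$ is semiprojective. By Theorem \ref{thm:semi} with $L=\cO_{\overline Y}(d)$, the category $\cC=\MF(\overline Y,W)$ has a stability condition. In particular, it is idempotent complete \cite{LC}.

By Euler's formula, the critical locus $C_1$ of $W|_Y$ is the singular locus of $Y_0$. As $C_1$ is proper, the singular locus of $\overline Y_0$ is a disjoint union of closed sets $C_1\sqcup C_2$, with $C_2\cap Y=\varnothing$. Let $\cC_i\subset\cC$ be the thick subcategory generated by the complexes supported on $C_i$. These two subcategories are orthogonal by \eqref{eq:colim}.

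For $j\gg0$, the map $E\to\Psi^jE$ vanishes on the smooth locus of $\overline Y_0$. So it factors through a complex supported on $C_1\sqcup C_2$. As this map is invertible in $\cC$, we get $\cC=\cC_1\times\cC_2$. The restriction functor $\cC\to\MF(Y,W)$ is essentially surjective and kills $\cC_2$. It is fully faithful on $\cC_1$ by \eqref{eq:colim}, which holds for $Y$ as well. Thus $\MF(Y,W)\cong\cC_1$, and the stability condition restricts to this factor.

Finally, let $g_0\colon Y'\to\overline Y_0$ be equivariant with $Y'$ smooth and projective, and let $G'\in\rD(Y')$. The cone of $\Psi^{j-1}E\to\Psi^jE$ is $\iota^!\iota_*\Psi^jE$. By \eqref{eq:colim}, $R\Hom_\cC(g_{0*}G',E)$ is filtered by the complexes $R\Hom(\iota_*g_{0*}G',\Psi^j\iota_*E)$. By Grothendieck duality, their sum computes $\bH^*(\iota_*E)$ for a projective test, and every projective test arises in this way. Hence test functionals are Euler pairings. On $\cC_1$ they are pairings with objects of $\cC_1$, which proves the assertion about $Z$.

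By Lemma \ref{lem:loc} and Theorem \ref{thm:glue}, the inequality of Theorem \ref{thm:main} holds for $G=g_{0*}G'$. The objects $G$ for which it holds form a thick subcategory. By equivariant resolution and induction on the support, this subcategory contains every complex supported on $C_1$, and hence all of $\cC_1$.
\end{proof}

\end{document}
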